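\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observations}[theorem]{Observations}
\numberwithin{equation}{section}

\newcommand{\KK}{\mathbb K}
\newcommand{\kx}{\KK^*}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Znn}{\Z_{\ge0}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cb}{\mathbf c}
\newcommand{\bfq}{\boldsymbol q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\AD}{AD}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\rank}{rank}
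\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Span}{span}

\begin{document}

\title{Birational classification and rigidity of quantum tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two quantum tori have isomorphic division rings of fractions only if they are isomorphic. The base field and the parameters are arbitrary, roots of unity included. This classifies quantum affine spaces, quantum cluster algebras and quantum nilpotent algebras up to birational equivalence. We then prove a rigidity theorem: up to an inner automorphism, every isomorphism of these division rings respects a canonical grading, which records the truly multiparameter directions of the torus. As applications, we determine exactly when all automorphisms are products of inner and monomial ones, give generators for the automorphism groups of further families, and obtain counterexamples to birational cancellation and to the quantum Noether problem.
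\end{abstract}

\maketitle

\section{Introduction}

We solve the isomorphism problem for the division rings of fractions of quantum tori, and prove a rigidity theorem for the isomorphisms between them. For a multiplicatively skew-symmetric $n\times n$ matrix $\bfq=(q_{ij})$ over a field $\KK$, the quantum torus $T_{\bfq}$ has generators $x_1^{\pm1},\dots,x_n^{\pm1}$ and relations $x_ix_j=q_{ij}x_jx_i$. Its division ring of fractions is called a \emph{quantum Weyl field}. Quantum affine spaces, quantum cluster algebras and quantum nilpotent algebras all have division rings of fractions of this form \cite[Sections 4, 5]{GY}, so both results apply to all of these algebras.

To separate quantum Weyl fields, Alev and Dumas \cite{AD} showed that the subgroup of $\kx$ generated by the $q_{ij}$ is an invariant of $\Fract T_{\bfq}$. Goodearl and Yakimov \cite{GY} denote it by $\AD$. They derived from it an invariant $\tw_\Gamma$ of $\Gamma$-graded algebras up to cocycle twist, in order to recognize truly multiparameter algebras, and showed that both are unaffected by polynomial extensions. We obtain a complete invariant (Theorem \ref{classification}):
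\[
\Fract T_{\bfq}\cong\Fract T_{\bfq'}
\iff T_{\bfq}\cong T_{\bfq'}
\iff \bfq,\ \bfq'\ \text{lie in one $\GL_n(\Z)$-orbit}.
\]
The problem was treated by Panov in the uniparameter case \cite{Pa}, by Artamonov for independent parameters \cite{Ar1}, and by Richard for simple quantum tori \cite[Th\'eor\`eme 4.2]{Ri1}; see the introduction of \cite{Ri2}. We allow any center and any torsion in the group of parameters. It follows that polynomial variables can be cancelled birationally when $\AD$ is torsion-free, but not in general (Corollary \ref{cancel}, Example \ref{five}). A graded form of the theorem refines $\tw_\Gamma$ to a complete birational twist invariant (Corollary \ref{twist}).

Our second result describes the isomorphisms themselves. Let $\chi$ be the bicharacter on $L=\Z^n$ defined by $\bfq$. Call $a\in L$ \emph{uniparameter} if the group $\chi(a,L)\subseteq\kx$ has rank at most one, and let $U$ be the smallest direct summand of $L$ containing all uniparameter vectors. We prove that \emph{every isomorphism of quantum Weyl fields becomes homogeneous for the gradings by $L/U$ after composition with an inner automorphism} (Theorem \ref{rigidity}, Corollary \ref{graded}). No compatibility with a filtration, a valuation or a subalgebra is assumed. For instance, the grading of a generically twisted symmetric quantum nilpotent algebra of rank at least three is determined, up to conjugation, by its division ring of fractions (Example \ref{cgl}).

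When $U=0$, every endomorphism of $\Fract T_{\bfq}$ is the product of an inner automorphism and an automorphism of $T_{\bfq}$, so that
\[
\Out(\Fract T_{\bfq})\cong\Out(T_{\bfq}).
\]
The condition $U=0$ is also necessary for such a factorization (Theorem \ref{sharp}). It holds for independent parameters when $n\ge3$, and it can hold with only two parameters. In these cases the fixed ring of the involution $x_i\mapsto x_i^{-1}$ is not a quantum Weyl field (Corollary \ref{noether}). We also find generators for the automorphism groups of generic quantized Weyl fields, and of all quantum Weyl fields in three variables with center $\KK$ and torsion-free $\AD$-invariant (Theorem \ref{generators}, Example \ref{weyl}).

Earlier descriptions of automorphisms pass through completions. For $n=2$, Artamonov and Cohn \cite{AC} factored endomorphisms using conjugation by power series, and Fryer \cite{Fr} showed that these series need not lie in the division ring. Independent parameters with $n\ge3$ were studied by Artamonov \cite{Ar2}. To our knowledge that description also involves conjugation in a completion, but we have not been able to consult the text, and we claim no priority for whatever part of Example \ref{rigidex}(1) it contains. Yakimov's rigidity theorem \cite{Ya} concerns unipotent automorphisms of completed quantum tori which, together with their inverses, send the generators to Laurent polynomials.

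We construct the conjugating element inside the division ring. Given a second quantum torus in $\Fract T_{\bfq}$, we first find a bimodule over the two tori whose Gelfand--Kirillov dimension is only $n$. In a direction outside $U$, two independent parameters move the poles of elements of this bimodule, and the growth bound forces those poles to be bounded. A convexity argument then produces the conjugating element.

\medskip
\noindent{\bf Notation.}
The field $\KK$ is arbitrary, and all algebra homomorphisms are unital and $\KK$-linear. The rank of an abelian group is its torsion-free rank. We write $e_1,\dots,e_n$ for the standard basis of $\Z^n$, and $|a|:=\sum_i|a_i|$ for $a\in\Z^n$.

\section{Quantum tori and initial forms}

In this section we fix notation and record the basic properties of monomial valuations.

\begin{definition}
Let $L=\Z^n$ with $n\ge1$, and let $\chi:L\times L\to\kx$ be an alternating bicharacter. Write $T=T_\chi$ for the quantum torus with parameters $q_{ij}=\chi(e_i,e_j)$. The elements $x^a:=x_1^{a_1}\cdots x_n^{a_n}$, for $a\in L$, form a basis of $T$, and
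\[
x^ax^b\in\kx x^{a+b},\qquad x^ax^b=\chi(a,b)\,x^bx^a .
\]
Their nonzero scalar multiples are called \emph{monomials}; they are the units of $T$. The subalgebra $\OO$ generated by $x_1,\dots,x_n$ is the \emph{quantum affine space}. Both $\OO$ and $T$ are noetherian domains, with division ring of fractions $D=D_\chi$.

For a subgroup $M\subseteq L$, let $T(M)$ be the span of the $x^a$ with $a\in M$, and let $D(M):=\Fract T(M)\subseteq D$. These subalgebras are stable under conjugation by monomials. Set
\[
\rad\chi:=\{a\in L\mid\chi(a,L)=1\},
\]
and let $\langle\chi\rangle\subseteq\kx$ be the group generated by the values of $\chi$. This group is $\AD(D)$ \cite[Proposition 3.9]{AD}.
\end{definition}

For a second pair $(L',\chi')$, with $L'=\Z^m$, we write $T'$, $D'$ and $y^b$. An \emph{isometry} is a group homomorphism $\sigma:L'\to L$, not necessarily injective, such that $\chi(\sigma b,\sigma b')=\chi'(b,b')$ for all $b,b'$. A bijective isometry gives an isomorphism $T'\to T$, $y_i\mapsto x^{\sigma(e_i)}$. Automorphisms of $T$, and their extensions to $D$, are called \emph{monomial}.

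\begin{definition}
Set $V:=\Hom(L,\R)$. For $v\in V$ and $0\ne f=\sum_af_ax^a\in T$, the \emph{value} and the \emph{initial form} of $f$ are
\[
v(f):=\min\{v(a)\mid f_a\ne0\},\qquad
\ini_v(f):=\sum_{v(a)=v(f)}f_ax^a .
\]
Since $T$ is a domain, $v(fg)=v(f)+v(g)$ and $\ini_v(fg)=\ini_v(f)\ini_v(g)$. Hence both maps extend to group homomorphisms
\[
v:D^*\longrightarrow\R,\qquad \ini_v:D^*\longrightarrow D^* .
\]
Put $v(0):=\infty$. We call $v\in V$ \emph{generic} if it is injective on $L$. The notation $\ker v$ always refers to the kernel in $L$.
\end{definition}

\begin{observations}\label{obs}
Each of the following is checked in $T$ and then extended to fractions, using a common left denominator in (2).

(1) If $d\in D^*$ and $c\in L$ satisfy $v(d)=v(c)$, then $\ini_v(d)\in x^cD(\ker v)^*$. Every element of $x^cD(\ker v)^*$ has value $v(c)$ and is its own initial form.

(2) Let $d_1,\dots,d_k\in D^*$, let $\gamma:=\min_iv(d_i)$, and let $s$ be the sum of those $\ini_v(d_i)$ for which $v(d_i)=\gamma$. If $s\ne0$, then $\sum_id_i$ has value $\gamma$ and initial form $s$. If $s=0$, then $v(\sum_id_i)>\gamma$. In particular, $v$ is a valuation, and elements with $\KK$-linearly independent initial forms are linearly independent.

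(3) Fix $d\in D^*$. The function $v\mapsto v(d)$ is continuous on $V$, and there are only finitely many distinct elements $\ini_v(d)$. Each $v\in V$ has a neighborhood on which $w(d)=w(\ini_v(d))$.

(4) If $v$ is generic, then $\ini_v(d)\in\kx x^{\nu_v(d)}$ for a homomorphism $\nu_v:D^*\to L$. If $dd'=\alpha d'd$ with $\alpha\in\kx$, then $\alpha=\chi(\nu_v(d),\nu_v(d'))$. Thus every algebra homomorphism $\phi:T'\to D$ gives an isometry
\begin{equation}\label{sigma}
\sigma_v:L'\longrightarrow L,\qquad\sigma_v(b):=\nu_v(\phi(y^b)).
\end{equation}
\end{observations}

\begin{lemma}\label{subfield}
Let $v$ be generic, and let $C$ be a division subalgebra of $D$ with $\nu_v(C^*)=L$.

{\rm(a)} If $\rad\chi=0$, then $C$ has center $\KK$.

{\rm(b)} If $C\cong D'$, then $\rank L'\ge n$.
\end{lemma}

\begin{proof}
(a) By Observation \ref{obs}(4), every nonzero central element $d$ of $C$ has $\nu_v(d)=0$. So $\alpha:=\ini_v(d)$ lies in $\kx$. The central element $d-\alpha$ has positive value, and therefore it is zero.

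(b) Identify $C$ with $D'$. The set $\nu_v(T'\setminus\{0\})$ generates $L$, so there are $f_1,\dots,f_n\in T'$ with linearly independent images under $\nu_v$. The products $f_1^{k_1}\cdots f_n^{k_n}$, for $k\in\Znn^n$, have linearly independent initial forms. Hence the Gelfand--Kirillov dimension of $T'$, which is $\rank L'$, is at least $n$.
\end{proof}

\section{The isomorphism problem for quantum Weyl fields}

In this section we classify quantum Weyl fields, with or without a grading, and apply the result to polynomial extensions and cocycle twists.

The leading exponent map \eqref{sigma} is a standard tool; compare \cite{FSSS,AD,Ri1}. For commutative tori with a grading, in characteristic zero, the classification goes back to Reichstein and Youssin \cite{RY}, and Lin and Wang \cite{LW} extended it to infinite rank. Our division into cases according to the injectivity of $\sigma_v$ also appears in \cite[Lemma 2.6]{LW}.

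\subsection{Bicharacters on finitely generated abelian groups}
Fix abelian groups $G$ and $\Gamma$. A \emph{triple} $(\Lambda,\chi,\pi)$ consists of a finitely generated abelian group $\Lambda$, an alternating bicharacter $\chi$ on $\Lambda$ with values in $G$, and a homomorphism $\pi:\Lambda\to\Gamma$. A \emph{morphism} of triples is a group homomorphism preserving $\chi$ and $\pi$. The \emph{radical} of a triple is $\rad\chi\cap\ker\pi$, and the triple is \emph{reduced} if its radical is zero. The quotient by the radical is a reduced triple, called the \emph{reduction}. Note that if a morphism sends $b$ into the radical of its target, then $b$ lies in the radical of its source.

For $\Lambda$ free and $\Gamma=0$, part (a) below is Richard's theorem that endomorphisms of simple quantum tori are bijective \cite{Ri1}.

\begin{lemma}\label{triples}
{\rm(a)} Every endomorphism of a reduced triple is bijective.

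{\rm(b)} If there are morphisms in both directions between two triples, then their reductions are isomorphic.
\end{lemma}

\begin{proof}
(a) An endomorphism $f$ of a reduced triple $\Lambda$ is injective, so it is bijective on the torsion subgroup. Replace $G$ and $\Gamma$ by the subgroups generated by the values of $\chi$ and $\pi$, which are finitely generated. If $\chi(a,\Lambda)$ and $\pi(a)$ are torsion, then a positive multiple of $a$ lies in the radical, so $a$ is torsion. We may therefore factor out torsion and assume that $\Lambda$, $G$, $\Gamma$ are all torsion-free.

On the finitely generated group $M:=\Hom(\Lambda,G)\times\Gamma$, define $F(h,\gamma):=(h\circ f,\gamma)$. This map is injective because $f(\Lambda)$ has finite index in $\Lambda$. The map $j:\Lambda\to M$, $a\mapsto(\chi(a,-),\pi(a))$, is injective and satisfies $Fjf=j$. Hence
\[
j(\Lambda)\subseteq Fj(\Lambda)\subseteq F^2j(\Lambda)\subseteq\cdots .
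\]
This chain stabilizes, and the injectivity of $F$ gives $Fj(\Lambda)=j(\Lambda)=Fjf(\Lambda)$. Thus $f(\Lambda)=\Lambda$.

(b) Let $\sigma:L'\to L$ be one of the morphisms, let $\Lambda'$, $\Lambda$ be the reductions, and let $H$ be the image of $\sigma(L')$ in $\Lambda$. Sending the class of $\sigma(b)$ to the class of $b$ gives a well defined surjective morphism $p:H\to\Lambda'$. So $\rank\Lambda'\le\rank H\le\rank\Lambda$. By symmetry these ranks are equal, and $\ker p$ is finite. Consequently,
\[
|\ker p|\cdot|\Lambda'_{\rm tors}|=|H_{\rm tors}|\le|\Lambda_{\rm tors}| .
\]
By symmetry again, $\ker p=0$. Thus $p^{-1}$ is an injective morphism $\Lambda'\to\Lambda$. Likewise there is a morphism $\Lambda\to\Lambda'$. The composite $\Lambda\to\Lambda'\to\Lambda$ is surjective by (a), so $\Lambda'\to\Lambda$ is bijective.
\end{proof}

The next fact is well known (cf.\ \cite[Section 2]{RY}).

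\begin{lemma}\label{nielsen}
If an abelian group $\Lambda$ is generated by fewer than $n$ elements, then any two surjections $\Z^n\to\Lambda$ differ by an automorphism of $\Z^n$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Z g_1\oplus\dots\oplus\Z g_k$ with $k<n$, where $\Z g_i\cong\Z/d_i\Z$ and $d_1\mid\dots\mid d_k$, allowing $d_i=0$. We show by induction on $k$ that each surjection $p$ maps some basis of $\Z^n$ to $g_1,\dots,g_k,0,\dots,0$. The case $k=0$ is trivial.

Let $p_k:\Z^n\to\Z/d_k\Z$ be the last component of $p$. On a suitable basis its values are $(0,\dots,0,u)$ with $u$ a unit. Since $n\ge2$, elementary basis changes turn the last two values into $(1,u)$ and then into $(1,0)$. So $\Z^n=B\oplus\Z b$ with $p_k(B)=0$ and $p_k(b)=1$. As $d_k\Lambda=0$, we have $p(B)=p(\ker p_k)=\bigoplus_{i<k}\Z g_i$. Change $b$ by an element of $B$ so that $p(b)=g_k$, and apply the induction hypothesis to $p|_B$.
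\end{proof}

\subsection{The classification}
A homomorphism $\pi:L\to\Gamma$ grades $T$ by $\Gamma$. The quotients of nonzero homogeneous elements of $T$ are the elements of the sets $x^cD(\ker\pi)^*$, and we call these \emph{homogeneous of degree} $\pi(c)$. Given also $\pi':L'\to\Gamma$, an isomorphism $D'\to D$ is \emph{graded} if it and its inverse preserve homogeneous elements and their degrees. For $\Gamma=0$, every isomorphism is graded.

\begin{theorem}\label{classification}
There is a graded isomorphism $D_{\chi'}\to D_\chi$ if and only if there is a bijective isometry $\sigma:L'\to L$ with $\pi\sigma=\pi'$. In particular, the following are equivalent:
\begin{enumerate}
\item[(i)] $D_{\chi'}\cong D_\chi$;
\item[(ii)] $T_{\chi'}\cong T_\chi$;
\item[(iii)] there is a bijective isometry $(L',\chi')\to(L,\chi)$.
\end{enumerate}
\end{theorem}

\begin{proof}
A bijective isometry with $\pi\sigma=\pi'$ gives a graded isomorphism of the tori, and hence of their division rings. Conversely, let $\phi:D'\to D$ be a graded isomorphism. By Lemma \ref{subfield}(b) and symmetry, $\rank L'=n$. Fix a generic $v$. The isometry $\sigma_v$ of \eqref{sigma} satisfies $\pi\sigma_v=\pi'$, so it is a morphism of triples. In the same way, $\phi^{-1}$ gives a morphism in the other direction.

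Suppose that $\sigma_v$ is injective. Then the elements $\phi(y^b)$ have distinct values, so $\nu_v(\phi(f))\in\sigma_v(L')$ for all nonzero $f\in T'$. Taking quotients, we get $L=\nu_v(D^*)\subseteq\sigma_v(L')$. Thus $\sigma_v$ is the required bijection.

Otherwise $\ker\sigma_v$ is a nonzero direct summand of $L'$ contained in the radical. Hence the reduction $\Lambda'$ of $L'$ is generated by fewer than $n$ elements. By Lemma \ref{triples}(b), $\Lambda'$ is isomorphic to the reduction $\Lambda$ of $L$. By Lemma \ref{nielsen}, this isomorphism lifts to a group isomorphism $\sigma:L'\to L$. The bicharacters and degree maps factor through the reductions, so $\sigma$ preserves them.
\end{proof}

\begin{corollary}\label{cancel}
Let $A$, $A'$ be Ore domains with $\Fract A\cong D_\chi$ and $\Fract A'\cong D_{\chi'}$, and let $s\ge1$. Then
\[
\Fract A[t_1,\dots,t_s]\cong\Fract A'[t_1,\dots,t_s]
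\]
if and only if $\rank L=\rank L'$ and $(L/\rad\chi,\chi)\cong(L'/\rad\chi',\chi')$. If this holds and $\AD(A)$ is torsion-free, then $\Fract A\cong\Fract A'$.
\end{corollary}

\begin{proof}
Adjoining the variables replaces $L$ by $L\oplus\Z^s$, with $\Z^s$ in the radical. The equivalence follows from Theorem \ref{classification} and Lemma \ref{nielsen}. If $\langle\chi\rangle$ is torsion-free, then $L/\rad\chi$ is free, because it embeds in $\Hom(L,\langle\chi\rangle)$. Both radicals are then direct summands of the same rank, so $(L,\chi)\cong(L',\chi')$.
\end{proof}

\begin{example}\label{five}
For arbitrary $q,q'\in\kx$, the quantum planes with parameters $q$ and $q'$ have isomorphic division rings of fractions exactly when $q'=q^{\pm1}$. Let $q$ have order $5$ and take $q'=q^2$. Both reductions are $(\Z/5\Z)^2$, and they are isomorphic via $\operatorname{diag}(2,1)$. So the two division rings are not isomorphic, but they become isomorphic after adjoining one central variable. No invariant that is stable under polynomial extensions can separate them.
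\end{example}

Now let $\pi:L\to\Gamma$ be a surjection onto a free abelian group. Following \cite[Section 4]{GY}, a $\Gamma$-graded subalgebra $A$ with $\OO\subseteq A\subseteq T$ is said to have a \emph{quantum cluster}. The twist $A^\cb$ by a $2$-cocycle $\cb$ on $\Gamma$ has a quantum cluster with bicharacter
\begin{equation}\label{chic}
\chi_\cb(a,b)=\chi(a,b)\,\cb^\#(\pi a,\pi b),\qquad\cb^\#(s,t):=\cb(s,t)\cb(t,s)^{-1},
\end{equation}
and every alternating bicharacter on $\Gamma$ has the form $\cb^\#$. The invariant $\tw_\Gamma(A):=\bigcap_\cb\AD(A^\cb)$ is the group generated by $\chi(\ker\pi,L)$. See \cite[Proposition 2.2, Theorem 4.4 and its proof]{GY} for these facts. The pairing of $\ker\pi$ with $L$ is itself a complete invariant.

\begin{corollary}\label{twist}
Let $A$, $A'$ be $\Gamma$-graded algebras with quantum clusters. There is a graded isomorphism $\Fract A'\to\Fract A^\cb$ for some $\cb$ if and only if there is a group isomorphism $\sigma:L'\to L$ such that $\pi\sigma=\pi'$ and
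\[
\chi(\sigma a,\sigma b)=\chi'(a,b),\qquad\forall\,a\in\ker\pi',\ b\in L'.
\]
\end{corollary}

\begin{proof}
The displayed condition says that the quotient of $\chi'$ by $\chi\circ(\sigma\times\sigma)$ comes from an alternating bicharacter on $\Gamma$. Apply \eqref{chic} and Theorem \ref{classification}.
\end{proof}

\begin{remark}
The same proof settles the Poisson isomorphism problem studied by Goodearl and Launois \cite{GL}. Give $\KK(x_1,\dots,x_n)$ the bracket $\{x^a,x^b\}=\lambda(a,b)x^{a+b}$, where $\lambda:L\times L\to\KK$ is alternating and biadditive. For generic $v$ and nonzero Laurent polynomials $f$, $g$, the element
\[
\{f,g\}/fg-\lambda(\nu_v(f),\nu_v(g))
\]
has positive value. It takes products to sums in each argument, so the same holds for all nonzero $f$, $g$. This replaces Observation \ref{obs}(4). Taking $G=(\KK,+)$, we conclude that two such Poisson fields are isomorphic exactly when their forms are $\GL_n(\Z)$-equivalent.
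\end{remark}

\section{Bimodules of minimal growth}

In this section we show that $T$ is linked to any other quantum torus in $D$ by a bimodule that grows no faster than $T$. Such bimodules are analogous to holonomic modules over Weyl algebras, and our use of multiplicities is modeled on Bernstein's \cite{Be}.

\begin{proposition}\label{growth}
Let $Y_1,\dots,Y_m\in D^*$ satisfy $Y_iY_j\in\kx Y_jY_i$, and write $Y^b:=Y_1^{b_1}\cdots Y_m^{b_m}$. There exists $d_0\in D^*$ such that the spaces
\[
N_r:=\Span_\KK\{x^ad_0Y^b\mid a\in\Z^n,\ b\in\Z^m,\ |a|+|b|\le r\}
\]
satisfy $\dim N_r=O(r^n)$.
\end{proposition}

\begin{proof}
For $0\le k\le m$ and $d\in D^*$, set
\[
F^k_r(d):=\Span_\KK\{x^adY^b\mid a\in\Znn^n,\ b\in\Znn^k,\ |a|+|b|\le r\},
\]
and $h^k_d(r):=\dim F^k_r(d)$. Order the exponents $(a,b)$ by total degree and then lexicographically. Those for which $x^adY^b$ lies in the span of the earlier elements form a set closed under adding $\Znn^{n+k}$, and $h^k_d(r)$ counts the remaining exponents of degree at most $r$. Thus $h^k_d$ is the cumulative Hilbert function of a commutative polynomial ring modulo a monomial ideal, and it agrees with a polynomial for large $r$. The degree is at least $n$, since the $x^ad$ are linearly independent.

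We show by induction on $k$ that $h^k_d$ has degree exactly $n$ for some $d$. This is clear for $k=0$. Assume it for some $k<m$. Whenever $h^k_d$ has degree $n$, we have
\[
h^k_d(r)=\mu(d)\,r^n/n!+O(r^{n-1})
\]
for a positive integer $\mu(d)$. Choose such a $d$ with $\mu(d)$ minimal. Put $F_r:=F^k_r(d)$ and $Y:=Y_{k+1}$, and note that $F_rY=F^k_r(dY)$.

Write $dYd^{-1}=g^{-1}f$ with nonzero $f,g\in\OO$, of degrees at most $s$. The element $d':=fd=gdY$ satisfies
\[
F^k_{r-s}(d')\subseteq F_r\cap F_rY .
\]
So $h^k_{d'}$ has degree $n$, and $\mu(d')\ge\mu(d)$ by minimality. Therefore
\[
\dim\bigl((F_r+F_rY)/F_r\bigr)\le h^k_d(r)-h^k_{d'}(r-s)\le Cr^{n-1}
\]
for some constant $C$ and all large $r$. Right multiplication by $Y^j$ gives the same bound for $(F_rY^j+F_rY^{j+1})/F_rY^j$. Since $F^{k+1}_r(d)\subseteq\sum_{j=0}^rF_rY^j$, we obtain $h^{k+1}_d(r)\le h^k_d(r)+Cr^n$. This completes the induction.

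Choose $d_0$ such that $h^m_{d_0}$ has degree $n$. Multiplication by $(x_1\cdots x_n)^r$ on the left and by $(Y_1\cdots Y_m)^r$ on the right embeds $N_r$ in $F^m_{(n+m+1)r}(d_0)$.
\end{proof}

\section{Rigidity in the multiparameter directions}

This section contains the rigidity theorem and its proof. We study the functions $v\mapsto v(d)$ for $d$ in the bimodule of Proposition \ref{growth}. These are differences of support functions of Newton polytopes, as in the work of Friedl and Tillmann \cite{FT}. The idea of relating the growth of modules over quantum tori to monomial valuations is due to Brookes and Groves \cite{BrG}. We need no results from either paper.

\subsection{The rigidity theorem}

\begin{definition}
A vector $a\in L$ is \emph{uniparameter} if $\rank\chi(a,L)\le1$. Let $U=U(\chi)$ be the intersection of $L$ with the $\Q$-span of the uniparameter vectors. This is a direct summand of $L$ containing $\rad\chi$.
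\end{definition}

\begin{theorem}\label{rigidity}
Let $\phi:T_{\chi'}\to D_\chi$ be an algebra homomorphism, and assume that
\[
\rank(L'/\rad\chi')\ge\rank(L/\rad\chi).
\]
Let $\sigma:L'\to L$ be any of the isometries \eqref{sigma}. Then there exists $z\in D_\chi^*$ such that
\[
z\,\phi(y^b)\,z^{-1}\in x^{\sigma(b)}D(U)^*,\qquad\forall\,b\in L'.
\]
\end{theorem}

We keep these hypotheses until the theorem is proved. For generic $v$, the image of $\sigma_v(L')$ in $L/\rad\chi$ maps onto $L'/\rad\chi'$, as in the proof of Lemma \ref{triples}(b). The rank assumption therefore implies that
\begin{equation}\label{index}
\sigma_v(L')+\rad\chi\ \text{ has finite index in }L .
\end{equation}
Put $Y_i:=\phi(y_i)$, so that $Y^b=\phi(y^b)$. Fix $d_0$ and $N_r$ as in Proposition \ref{growth}, and let $N:=\bigcup_rN_r$.

\subsection{Divisors at wall points}
We begin with a classical vanishing result for first cohomology.

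\begin{lemma}\label{cocycle}
Let $b\mapsto s_b$ be a homomorphism from $L'$ to a multiplicative abelian group $G$, with image of rank at least $2$. Suppose that elements $\delta_b$ of the group ring $\Z[G]$ satisfy $\delta_{b+b'}=s_{b'}\delta_b+\delta_{b'}$. Then there is a unique $\eps\in\Z[G]$ such that $\delta_b=(1-s_b)\eps$ for all $b\in L'$.
\end{lemma}

\begin{proof}
Exchanging $b$ and $b'$ in the hypothesis gives
\begin{equation}\label{symm}
(1-s_b)\delta_{b'}=(1-s_{b'})\delta_b .
\end{equation}
Choose $b_1,b_2$ such that $s_1:=s_{b_1}$ and $s_2:=s_{b_2}$ are multiplicatively independent. Then $\Z[G]$ is a free module over the factorial ring $\Z[s_1^{\pm1},s_2^{\pm1}]$, in which $1-s_1$ and $1-s_2$ are coprime. By \eqref{symm}, $\delta_{b_1}=(1-s_1)\eps$ for a unique $\eps$. For any $b$, we get $(1-s_1)\delta_b=(1-s_b)(1-s_1)\eps$, and the factor $1-s_1$ can be cancelled.
\end{proof}

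Call $v\in V$ a \emph{wall point} if $\ker v$ has rank one. For each wall point fix a generator $a$ of $\ker v$, called its \emph{direction}, and put $t:=x^a$. For $d\in D^*$, we can write $\ini_v(d)=x^c\rho(t)$ with $\rho\in\KK(t)^*$, where $c$ is unique modulo $\Z a$. In the group ring $\Z[\overline\KK{}^*]$, with basis elements $[\alpha]$, define
\[
\dv_v(d):=\sum_{\alpha\in\overline\KK{}^*}\operatorname{ord}_\alpha(\rho)\,[\alpha],
\qquad s_v(d):=[\chi(c,a)].
\]
Neither depends on the choice of $c$. We order the group ring coefficientwise, and write $\deg$ for the sum of the coefficients.

The relation $\rho(t)x^{c'}=x^{c'}\rho(\chi(a,c')t)$ gives
\begin{equation}\label{product}
\dv_v(dd')=s_v(d')\dv_v(d)+\dv_v(d').
\end{equation}
In particular, $\deg\dv_v:D^*\to\Z$ is a homomorphism. It is nonnegative on $T\setminus\{0\}$.

A polynomial $P$ with $P(0)\ne0$ satisfies $w(P(t))=\deg P\cdot\min(0,w(a))$ for all $w\in V$. By Observation \ref{obs}(3), there is thus $c_0\in L$ such that
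\begin{equation}\label{bend}
w(d)=w(c_0)+\deg\dv_v(d)\cdot\min(0,w(a))\qquad\text{for all $w$ near $v$}.
\end{equation}

\begin{proposition}\label{poles}
Let $v$ be a wall point with direction $a\notin U$.

{\rm(a)} There is a unique $\eps_v$ such that $\dv_v(Y^b)=(1-s_v(Y^b))\,\eps_v$ for all $b\in L'$. In particular, $\deg\dv_v(Y^b)=0$.

{\rm(b)} Every nonzero $d\in N$ satisfies $\dv_v(d)\ge\eps_v$.
\end{proposition}

\begin{proof}
(a) Put $s_b:=s_v(Y^b)$. If $v'$ is generic and close to $v$, then $\nu_{v'}(Y_i)=\nu_{v'}(\ini_v(Y_i))$ for all $i$. Hence $s_b=[\chi(\sigma_{v'}(b),a)]$. By \eqref{index}, the $s_b$ form a subgroup of finite index in $\chi(L,a)$. That group has rank at least $2$, because $a\notin U$. Apply \eqref{product} and Lemma \ref{cocycle}.

(b) By (a) and \eqref{product},
\begin{equation}\label{shift}
\dv_v(dY^b)-\eps_v=s_b\,(\dv_v(d)-\eps_v).
\end{equation}
Let $\Sigma\subset\overline\KK{}^*$ be the finite set on which $\dv_v(d)-\eps_v$ has negative coefficients, and suppose that $\Sigma\ne\varnothing$. Choose $b_1,b_2$ such that $s_1:=s_{b_1}$ and $s_2:=s_{b_2}$ are independent. Replacing $b_1,b_2$ by large multiples, we may assume that the translates $s_1^is_2^j\Sigma$, for $(i,j)\in\Z^2$, are pairwise disjoint.

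Write $L=M\oplus\Z a$ and
\[
d_{ij}:=dY^{ib_1+jb_2},\qquad\ini_v(d_{ij})=x^{c_{ij}}\rho_{ij}(t),\qquad c_{ij}\in M .
\]
Here $c_{ij}$ is an affine function of $(i,j)$. By \eqref{shift}, at a point of $s_1^is_2^j\Sigma$ the order of $\rho_{ij}$ is less than the corresponding coefficient of $\eps_v$, while the order of every other $\rho_{i'j'}$ is at least that coefficient. So the $\rho_{ij}$ are linearly independent over $\KK$.

Now consider the elements
\[
x^{c-c_{ij}}d_{ij},\qquad c\in M,\quad|c|\le r,\quad0\le i,j\le r .
\]
Up to scalars, their initial forms are the $x^c\rho_{ij}(t)$. These are linearly independent, since the sum $\sum_{c\in M}x^c\KK(t)$ is direct. Hence the elements themselves are linearly independent. Their number grows like $r^{n-1}\cdot r^2$, and they all lie in $N_{Cr}$ for some constant $C$. This contradicts Proposition \ref{growth}.
\end{proof}

\begin{corollary}\label{denominator}
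There is a nonzero $f\in T$ such that $\deg\dv_v(fd)\ge0$ for all nonzero $d\in N$ and all wall points $v$ with direction outside $U$.
\end{corollary}

\begin{proof}
Write $Y_i=g_i^{-1}f_i$ with $f_i,g_i\in T$. Let $S$ be the finite set of primitive vectors $a\in L$ for which two exponents of some $f_i$, or two exponents of some $g_i$, differ by a nonzero multiple of $a$. If the direction of $v$ is not in $S$, then all $\ini_v(Y_i)$ are monomials, and $\eps_v=0$.

In general, $\eps_v$ is determined by the direction of $v$ and the elements $\ini_v(Y_i)$. By Observation \ref{obs}(3), only finitely many $\eps_v$ occur. Choose $k\ge0$ with $\deg\eps_v\ge-k$ for all of them, and put $f:=\prod_{a\in S}(1+x^a)^k$, in any order. Then $\deg\dv_v(f)\ge-\deg\eps_v$ in every case, and Proposition \ref{poles}(b) applies.
\end{proof}

\subsection{Proof of Theorem \ref{rigidity}}
Set $U^\perp:=\{w\in V\mid w(U)=0\}$, and fix $f$ as in Corollary \ref{denominator}. We first turn the estimates at wall points into a global statement.

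\begin{lemma}\label{concave}
For each nonzero $d\in N$, the function $w\mapsto w(fd)$ is concave on $U^\perp$. For each $b\in L'$, the function $w\mapsto w(Y^b)$ is linear on $U^\perp$.
\end{lemma}

\begin{proof}
Fix $0\ne w\in U^\perp$. Consider those generic $v_0\in V$ which lie in none of the subspaces
\[
\{v\in V\mid v(a)=v(a')=0\}+\R w,\qquad a,a'\in L\ \text{linearly independent}.
\]
They form the complement of countably many proper subspaces, so they are dense in $V$. Each point of the line $v_0+\R w$ is generic or is a wall point. In the second case its direction $a$ satisfies $w(a)\ne0$, since $v_0(a)\ne0$, and so $a\notin U$.

Near a generic point, both $v\mapsto v(fd)$ and $v\mapsto v(Y^b)$ are linear. Near a wall point on the line, the first is concave and the second is linear, by \eqref{bend}, Corollary \ref{denominator} and Proposition \ref{poles}(a). Hence the first is concave and the second is affine on the whole line. By continuity, this holds on every line parallel to $w$. Thus it holds on every line in $U^\perp$. The second function vanishes at $0$, so it is linear on $U^\perp$.
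\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{rigidity}}]
There is nothing to prove if $U=L$, so assume $U\ne L$. Put $E:=D(U)$, and note that every $w\in U^\perp$ vanishes on $E^*$. Choose $u\in V$ with $\ker u=U$. Define a homomorphism $\nu:D^*\to L/U$ by $\nu(d):=c+U$ when $\ini_u(d)\in x^cE^*$. By Observation \ref{obs}(3),
\begin{equation}\label{germ}
w(d)=w(\nu(d))\qquad\text{for all $w\in U^\perp$ near $u$}.
\end{equation}
Lift $b\mapsto\nu(Y^b)$ to a homomorphism $\tau:L'\to L$. By \eqref{germ} and Lemma \ref{concave}, $w(Y^b)=w(\tau(b))$ for all $w\in U^\perp$. So the operators
\[
\theta_b:D\longrightarrow D,\qquad\theta_b(d):=(x^{\tau(b)})^{-1}d\,Y^b,
\]
preserve every valuation $w\in U^\perp$. Set
\[
W:=\sum_{b\in L'}E\,\theta_b(d_0).
\]
This left $E$-subspace is stable under all $\theta_b$, because monomials normalize $E$ and $\theta_b\theta_{b'}\in\kx\theta_{b+b'}$.

We claim that $\nu$ takes only finitely many values on $W\setminus\{0\}$. Let $0\ne d\in W$. Then $w(d)\ge w(d_0)$ for all $w\in U^\perp$. Clearing denominators, we find $0\ne g\in T(U)$ with $gd\in N$. So $w\mapsto w(fd)=w(fgd)$ is concave on $U^\perp$. A concave function which agrees with a linear function on a nonempty open set is bounded above by it everywhere. Thus \eqref{germ} yields
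\[
w(\nu(fd))\ge w(fd)\ge w(fd_0),\qquad\forall\,w\in U^\perp .
\]
The right side does not depend on $d$. Let $w$ run through the coordinate functions for a basis of $L/U$ and their negatives. This confines $\nu(fd)$ to a finite set, and proves the claim.

Since $u(d)=u(\nu(d))$, we may choose $0\ne z\in W$ with $u(z)$ maximal. For $b\in L'$, the element $\theta_b(z)\in W$ has the same value as $z$. Hence $\ini_u(\theta_b(z))=e\ini_u(z)=\ini_u(ez)$ for some $e\in E^*$. By Observation \ref{obs}(2), the element $\theta_b(z)-ez$ of $W$ has value greater than $u(z)$, so it is zero. In other words,
\[
zY^bz^{-1}=x^{\tau(b)}e .
\]
Applying $\nu_v$ for a generic $v$ gives $\sigma_v(b)\in\tau(b)+U$. So $\tau$ may be replaced by $\sigma_v$.
\end{proof}

\subsection{The canonical grading}

\begin{corollary}\label{graded}
Let $\phi:D'\to D$ be an isomorphism, and put $U':=U(\chi')$. After composing $\phi$ with an inner automorphism, there is an isomorphism $\bar\sigma:L'/U'\to L/U$ such that
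\[
\phi\bigl(y^bD'(U')\bigr)=x^cD(U)\qquad\text{whenever }\bar\sigma(b+U')=c+U .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{classification}, $(L',\chi')\cong(L,\chi)$. So $L'/U'$ and $L/U$ have the same rank, and Theorem \ref{rigidity} applies. We may assume $z=1$. By \eqref{index}, the groups $\chi(\sigma b,L)$ and $\chi'(b,L')$ have the same rank for each $b$. Hence $\sigma(U')\subseteq U$ and $\phi(D'(U'))\subseteq D(U)$, which gives the inclusion $\subseteq$. The induced map $\bar\sigma$ has finite cokernel by \eqref{index}, so it is injective.

Choose $u\in V$ with $\ker u=U$, and let $\mathcal G$ be the group $\bigcup_by^bD'(U')^*$. The nonzero $L'/U'$-homogeneous components of an element of $T'$ are sent by $\phi$ to elements with distinct $u$-values, each equal to its own initial form. Therefore $\ini_u(\phi(T'\setminus\{0\}))\subseteq\phi(\mathcal G)$, and so $\ini_u(D^*)\subseteq\phi(\mathcal G)$. In particular, $x^cD(U)^*\subseteq\phi(\mathcal G)$ for every $c$. This gives the surjectivity of $\bar\sigma$ and the reverse inclusion.
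\end{proof}

\begin{example}\label{cgl}
Let $A$ be a symmetric quantum nilpotent algebra (symmetric CGL extension), graded by the character lattice $\Gamma$ of its maximal torus. By \cite[Theorem 5.2, Lemmas 5.4 and 5.7]{GY}, $A$ has a quantum cluster for which $\ker\pi$ has a basis of vectors $b_k$ with $\chi(b_k,L)$ cyclic. In view of \eqref{chic}, $\ker\pi\subseteq U(\chi_\cb)$ for every cocycle $\cb$.

Suppose that $\Gamma$ has a basis $\gamma_1,\dots,\gamma_r$ with $r\ge3$, and that the scalars $\cb^\#(\gamma_i,\gamma_j)$, for $i<j$, are multiplicatively independent modulo $\AD(A)$. If $\pi(a)\ne0$, then the image of $\chi_\cb(a,L)$ in $\kx/\AD(A)$ has rank $r-1\ge2$. Hence $U(\chi_\cb)=\ker\pi$. By Corollary \ref{graded}, the abstract division algebra $\Fract A^\cb$ determines $\Gamma$ and, up to conjugation, the $\Gamma$-grading. It also determines $\tw_\Gamma(A)$, which is generated by $\chi_\cb(U(\chi_\cb),L)$.
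\end{example}

\section{Automorphism groups of quantum Weyl fields}

In this section we apply Theorem \ref{rigidity} to endomorphisms of $D$, first when $U=0$ and then when $D(U)$ is commutative.

\begin{definition}
Let $L=H\oplus\Z c$ with $c\ne0$, and let $f$ be a nonzero central element of $D(H)$. The division ring $D$ is the ring of fractions of a skew Laurent ring over $D(H)$ in the variable $x^c$. So it has an automorphism which fixes $D(H)$ pointwise and sends $x^c$ to $x^cf$. We call these automorphisms \emph{elementary}.
\end{definition}

\subsection{A criterion for rigidity}

\begin{theorem}\label{sharp}
The following are equivalent:
\begin{enumerate}
\item[(i)] $\rank\chi(a,L)\ge2$ for all nonzero $a\in L$, that is, $U=0$;
\item[(ii)] every endomorphism of $D$ is the product of an inner and a monomial automorphism;
\item[(iii)] every automorphism of $D$ is such a product.
\end{enumerate}
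When they hold, $\Out D\cong\Out T$, and there is an exact sequence
\[
0\longrightarrow L\longrightarrow\Hom(L,\kx)\longrightarrow\Out D\longrightarrow\Aut(L,\chi)\longrightarrow1,
\]
in which $a\in L$ maps to $\chi(a,-)$.
\end{theorem}

\begin{proof}
Assume (i), and let $\phi$ be an endomorphism. By Theorem \ref{rigidity}, after conjugation we have $\phi(x^b)\in\kx x^{\sigma(b)}$ for all $b$. Since $\rad\chi=0$, Lemma \ref{triples}(a) shows that $\sigma$ is bijective. This proves (ii), which implies (iii).

Assume (iii). Then $v\mapsto v(\phi(x^c))$ is linear for all $\phi\in\Aut D$ and $c\in L$. This excludes $n=1$, where $x_1\mapsto1+x_1$ is an automorphism. Suppose that $a\ne0$ is uniparameter. Replacing $a$ by a multiple, we may assume that $\chi(a,L)$ is trivial or infinite cyclic. In either case there is a decomposition $L=H\oplus\Z c$ with $c\ne0$, $a\in H$ and $\chi(a,H)=1$. The elementary automorphism $\phi$ with $f=1+x^a$ has $v(\phi(x^c))=v(c)+\min(0,v(a))$, which is not linear. So (i) holds.

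Finally, suppose that conjugation by $z\in D^*$ is a monomial automorphism. Applying $\ini_v$ for a generic $v$ shows that it equals conjugation by the monomial $\ini_v(z)$. Thus $\Out T\to\Out D$ is injective, and it is surjective by (iii). The sequence is exact because $\Aut T$ is an extension of $\Aut(L,\chi)$ by the group $\Hom(L,\kx)$ of rescalings.
\end{proof}

\begin{example}\label{rigidex}
(1) Let $n\ge3$, and let the $q_{ij}$ with $i<j$ be multiplicatively independent. Then $\rank\chi(a,L)=n-1$ for $a\ne0$. An isometry of $L$ acts trivially on $\bigwedge^2L$. So it preserves all rational planes, hence all rational lines, and it equals $\pm1$. Every endomorphism of $D$ therefore has the form
\[
x_i\longmapsto\alpha_i\,z^{-1}x_i^{\eta}z,\qquad\alpha_i\in\kx,\quad z\in D^*,\quad\eta=\pm1 .
\]

(2) Let $n=4$, let $p,q\in\kx$ be independent, and set
\[
q_{12}=q_{34}=p,\qquad q_{13}=q_{24}^{-1}=q,\qquad q_{14}=q_{23}=1 .
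\]
Write $\chi=p^{\omega_1}q^{\omega_2}$ with integral alternating forms $\omega_1,\omega_2$. A uniparameter vector lies in the kernel of $k\omega_1+l\omega_2$ for some nonzero $(k,l)\in\Z^2$. That form has Pfaffian $k^2+l^2\ne0$. So $U=0$, although $\AD(D)$ has rank two.
\end{example}

Let $\iota$ be the involution $x_i\mapsto x_i^{-1}$ of $D$. For $n=2$ and characteristic zero, the fixed ring $D^\iota$ is isomorphic to $D$ (\cite[\S13.6]{SV}; see also \cite{Fr}). In higher rank, the analog of Noether's problem for $\iota$ can have a negative answer.

\begin{corollary}\label{noether}
If $U=0$, then $D^\iota$ is not isomorphic to any quantum Weyl field.
\end{corollary}

\begin{proof}
The ring $C:=D^\iota$ contains $x^a+x^{-a}$ for all $a\ne0$, so $\nu_v(C^*)=L$ for generic $v$. Suppose that $C\cong D_{\chi'}$. By Lemma \ref{subfield}, $\rad\chi'=0$ and $\rank L'\ge n$. By Theorem \ref{rigidity} and \eqref{index}, $C$ contains an element $d=z^{-1}x^az$ with $a\ne0$. For every $v\in V$, the valuation $v\circ\iota$ is the one attached to $-v\in V$. Hence $v(a)=v(d)=v(\iota(d))=-v(a)$ for all $v$, which is absurd.
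\end{proof}

\subsection{Generation by elementary automorphisms}
The analysis of cocycles in the next proof is a multiplicative form of the argument for the Ore--Sato theorem on hypergeometric terms (see \cite{AP}).

\begin{theorem}\label{generators}
Assume that $\langle\chi\rangle$ is torsion-free, $\rad\chi=0$, and $\chi(U,U)=1$. Then every endomorphism of $D$ is an automorphism, and $\Aut D$ is generated by inner, monomial and elementary automorphisms.
\end{theorem}

\begin{proof}
Here $T(U)$ is a commutative Laurent polynomial ring, with field of fractions $E:=D(U)$. The group $L$ acts on $E$ by $b\cdot e:=(x^b)^{-1}ex^b$, and $U$ acts trivially.

Let $\phi$ be an endomorphism. The isometry $\sigma$ of Theorem \ref{rigidity} is bijective by Lemma \ref{triples}(a). Composing $\phi$ with a monomial and an inner automorphism, we may thus assume that $\phi(x^b)=x^bg_b$ with $g_b\in E^*$. Then
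\begin{equation}\label{gcocycle}
g_{b+b'}=(b'\cdot g_b)\,g_{b'} .
\end{equation}
For $b\in U$, the symmetry of the left side gives $b'\cdot g_b=g_b$ for all $b'$. So $g_b$ is central in $D$, and $g_b\in\kx$ by Lemma \ref{subfield}(a). Since $U$ is a direct summand of $L$, a rescaling lets us assume that $g_b=1$ for $b\in U$.

Every solution $g:L\to E^*$ of \eqref{gcocycle} which is trivial on $U$ defines a homomorphism $T\to D$, $x^b\mapsto x^bg_b$. It is injective, because it fixes $T(U)$ and respects the grading by $L/U$. So it extends to an endomorphism $\phi_g$ of $D$ fixing $E$. As $\phi_g\phi_h=\phi_{gh}$, these maps are automorphisms. In particular, so is $\phi$.

Let $\delta_b$ be the divisor of $g_b$ with respect to the factorial ring $T(U)$. Since $L$ is finitely generated, the $\delta_b$ are supported on finitely many $L$-orbits $\Omega$ of height one primes. We show that for each $\Omega$, the component $\delta^\Omega$ is the divisor of a solution $h$ for which $\phi_h$ is inner or elementary. This suffices, for after dividing $g$ by these solutions, all $g_b$ are monomials and $\phi_g$ is monomial.

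Take a prime $(p)\in\Omega$, with $p$ normalized to have constant term $1$. Each $b\cdot p$ has the same exponents and the same constant term as $p$. So the stabilizer of $(p)$ is
\[
H=\{b\mid b\cdot p=p\}=\{b\mid\chi(a,b)=1\text{ for all exponents $a$ of $p$}\}.
\]
It contains $U$. The quotient $L/H$ is free because $\langle\chi\rangle$ is torsion-free, and nonzero because $\rad\chi=0$. The divisors supported on $\Omega$ form a copy of $\Z[L/H]$. If $s_b$ denotes the image of $b$ in this group ring, then $\delta^\Omega_{b+b'}=s_{b'}\delta^\Omega_b+\delta^\Omega_{b'}$.

If $\rank L/H\ge2$, then $\delta^\Omega_b=(1-s_b)\eps$ by Lemma \ref{cocycle}. Choose $e\in E^*$ with divisor $\eps$, and put $h_b:=e/(b\cdot e)$. Then $h$ has divisor $\delta^\Omega$, and $\phi_h$ is the inner automorphism $d\mapsto e^{-1}de$.

Otherwise $L=H\oplus\Z c$. For $b\in H$, identity \eqref{symm} gives $(1-s_c)\delta^\Omega_b=0$, so $\delta^\Omega_b=0$. Choose a product $f$ of integer powers of translates of $p$ with divisor $\delta^\Omega_c$. It is fixed by $H$, so it is central in $D(H)$. The corresponding elementary automorphism is $\phi_h$, where $h|_H=1$ and $h_c=f$. The divisor of $h$ agrees with $\delta^\Omega$ on $H$ and at $c$, and hence everywhere.
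\end{proof}

\begin{example}\label{weyl}
(1) Let $n=3$, with $\langle\chi\rangle$ torsion-free and $\rad\chi=0$. An integral alternating form of odd size is degenerate, so $\langle\chi\rangle$ has rank $2$ or $3$. In rank $3$ we have $U=0$. In rank $2$, the kernel of $\bigwedge^2L\to\langle\chi\rangle$ is spanned over $\Q$ by some $a\wedge a'$. A nonzero vector $c$ is uniparameter exactly when $a\wedge a'$ lies in the $\Q$-span of $c\wedge L$, that is, when $c\in\Q a+\Q a'$. So $\chi(U,U)=1$. Thus Theorem \ref{generators} applies to every quantum Weyl field in three variables with center $\KK$ and torsion-free $\AD$-invariant.

(2) Consider the quantized Weyl algebra $A_r^{Q,P}(\KK)$ with $r\ge2$, and assume that the parameters $q_i$ and $p_{ij}$ $(i<j)$ are multiplicatively independent. Take its quantum cluster $z_1,\dots,z_r,y_1,\dots,y_r$ from \cite[Example 4.7]{GY}, and put $u_i:=z_iz_{i-1}^{-1}$, with $z_0:=1$. The relations become
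\[
u_iu_j=u_ju_i,\qquad u_iy_j=q_i^{\delta_{ij}}y_ju_i,\qquad y_iy_j=p_{ij}y_jy_i .
\]
The exponent of each $u_i$ is uniparameter. A monomial involving $y_j$ has independent commutation scalars with $u_j$ and with any $y_i$, $i\ne j$. So $D(U)=\KK(u_1,\dots,u_r)$, and $\rad\chi=0$. Hence every endomorphism of $\Fract A_r^{Q,P}(\KK)$ is a product of inner, monomial and elementary automorphisms.
\end{example}

Theorem \ref{classification} holds for all parameters, whereas Theorem \ref{rigidity} gives no information when $U=L$. That case includes the uniparameter tori and their tensor products. It also includes the commutative tori, for which $\Aut D$ is the Cremona group. We make no claim about the automorphism groups in these cases.

\end{document}
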